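\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{On a gap theorem for complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^m$, $m\geq 2$, be a compact K\"ahler manifold with $Ric_M\geq -2(m+1)$. We prove that if the bottom of spectrum of its universal cover is close enough to the maximal value $m^2$, then $M$ is biholomorphic and Gromov--Hausdorff close to a quotient of $\mathbb{CH}^m$. The closeness required depends on $m$ and on an upper bound for either the volume or the Chern number $\chi(M,K_M)$. No diameter or noncollapsing assumption is made. Without such a bound the conclusion fails, but $M$ is still projective and of general type.
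\end{abstract}

\section{Introduction}

A lower bound on the Ricci curvature limits the bottom of spectrum $\lambda_1$ of a complete manifold, and much work has gone into the manifolds that reach the limit. By Cheng's theorem \cite{C}, $Ric\geq -(n-1)$ implies $\lambda_1\leq (n-1)^2/4$ in the noncompact case. X.~Wang \cite{W} proved that among universal covers of compact manifolds only $\mathbb{H}^n$ gives equality. Ledrappier and Wang \cite{LeW} reached the same conclusion from the weaker hypothesis that the volume entropy equals $n-1$.

This rigidity is stable. Chen, Rong and Xu \cite{CRX} showed that a compact manifold with $Ric\geq -(n-1)$, diameter at most $D$ and volume entropy at least $n-1-\varepsilon(n,D)$ is diffeomorphic and close to a hyperbolic manifold. Schroeder and Shah \cite{SS} showed that a volume bound cannot take the place of the diameter bound. The reason is that a hyperbolic cusp can be closed up arbitrarily far out. Already in dimension three, Dehn filling gives closed hyperbolic manifolds of bounded volume and unbounded diameter.

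For K\"ahler manifolds the model is $\mathbb{CH}^m$, with holomorphic sectional curvature $-4$. Li and Wang \cite{LW1,LW2} obtained the estimate $\lambda_1\leq m^2$ from a lower bound on the bisectional curvature, and Munteanu \cite{M1} obtained it from $Ric\geq -2(m+1)$. In \cite{M2} Munteanu proved that if the universal cover of a compact K\"ahler manifold with this Ricci bound has $\lambda_1=m^2$, then it is $\mathbb{CH}^m$. Stability theorems are known for $\mathbb{CP}^m$ (see \cite{DSS,HW}), but we know of none for $\mathbb{CH}^m$, even with a diameter bound.

We prove such a theorem here, and in contrast with the real case it needs no diameter bound. Write $\chi(M,K_M)=(-1)^m\chi(M,\mathcal{O}_M)$ for the Euler characteristic of the canonical bundle.

\begin{theorem}
Given $m\geq 2$, $V>0$ and $\eta>0$, there is $\varepsilon>0$ with the following property. Let $M^m$ be a compact K\"ahler manifold with $Ric_M\geq -2(m+1)$, and assume that
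\[
\Vol(M)\leq V\qquad\text{or}\qquad \chi(M,K_M)\leq V .
\]
If $\lambda_1(\widetilde M)\geq m^2-\varepsilon$, then $M$ is biholomorphic to a quotient of $\mathbb{CH}^m$, and its Gromov--Hausdorff distance to this quotient is less than $\eta$.
\end{theorem}

Letting $\eta\to0$ recovers the theorem of \cite{M2} for $m\geq 2$. Since $\chi(M,K_M)$ does not depend on the metric, we also obtain a spectral form of uniformization. A compact complex manifold of dimension $m\geq2$ is a ball quotient if and only if the supremum of $\lambda_1(\widetilde M)$, over its K\"ahler metrics with $Ric\geq-2(m+1)$, equals $m^2$.

The second case of Theorem 1 reduces to the first by the next result, in which neither bound is assumed.

\begin{theorem}
Given $m\geq2$ and $\eta>0$, there is $\varepsilon>0$ such that every compact K\"ahler manifold $M^m$ with $Ric_M\geq-2(m+1)$ and $\lambda_1(\widetilde M)\geq m^2-\varepsilon$ is projective, is of general type, and satisfies
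\[
\chi(M,K_M)\geq(1-\eta)\frac{m!}{\pi^m}\Vol(M).
\]
\end{theorem}

The constant is sharp, since complex hyperbolic manifolds give equality with $\eta=0$. Finally, the dependence on $V$ in Theorem 1 cannot be removed.

\begin{theorem}
For every $m\geq2$ and $\varepsilon>0$, the blow-up $M$ of some compact quotient of $\mathbb{CH}^m$ at one point has a K\"ahler metric with $Ric_M\geq-2(m+1)$ and $\lambda_1(\widetilde M)>m^2-\varepsilon$.
\end{theorem}

Let us comment on the proofs. We start from the integration by parts of \cite{M2} and keep its error terms. These show that $\widetilde M$ is close to $\mathbb{CH}^m$ near most points. Collapse is ruled out by adapting Furstenberg's proof of the Borel density theorem \cite{F}, in the spirit of the work on invariant random subgroups \cite{ABB}. The main point is then to exclude cusps. We show that the cross-section of a limiting cusp bounds in a nilpotent cover, and that a Chern--Simons invariant forbids this. Secondary invariants of cusp cross-sections were used for a different bounding problem by Long and Reid \cite{LR}. Theorem 2 uses the $L^2$ index theorem and Poincar\'e series as in Gromov's paper \cite{G}. The numbers $\varepsilon$ in Theorems 1 and 2 come from compactness arguments and are not effective.

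\section{Proof of Theorem 1}

We begin with notation. Throughout, $m\geq2$, $X=\widetilde M$, $\Gamma$ is the deck group, and
\[
\delta=m^2-\lambda_1(X)\leq\tfrac12 .
\]
We realize $H=\mathbb{CH}^m$ as the unit ball with center $o$. Constants $C$ depend only on $m$, constants $C(R)$ also depend on $R$, and $\av_B$ is the average over $B$. Indices refer to a unitary frame, normalized so that
\[
|\nabla v|^2=2v_\alpha v_{\bar\alpha},\qquad \Delta v=2v_{\alpha\bar\alpha},\qquad R_{\alpha\bar\beta}\geq-2(m+1)g_{\alpha\bar\beta}.
\]

We use the following facts about pointed complete $n$-manifolds, with a common lower Ricci bound, that converge in the Gromov--Hausdorff sense to a smooth $n$-manifold $Y$.
\begin{itemize}
\item The volumes of balls converge \cite{Co}, and hence so do the Riemannian measures.
\item On each ball of $Y$, the approximations can eventually be taken to be open topological embeddings whose images contain the corresponding balls of any fixed smaller radius. If $Y$ is compact, the manifolds are eventually diffeomorphic to $Y$. See \cite[Appendix 1]{CC2} and \cite[Section 3]{KM}.
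\item Closed groups of isometries subconverge to a closed group of isometries of $Y$, and the quotients converge to the quotient \cite{FY}.
\end{itemize}

\subsection{The integral estimate}

Let $\nu$ be the measure on the minimal positive harmonic functions $\xi$, normalized at a base point, for which $\int\xi\,d\nu=1$. Put $\nu_x=\xi(x)\nu$ and $v=-\log\xi$. Each $\nu_x$ is a probability measure. If $A$ is built from the derivatives of $v$, then $\int A(x)\,d\nu_x$ is $\Gamma$-invariant, and we write $\E A$ for its average over $M$. Results of Kaimanovich \cite{K} and Ledrappier \cite{L} give
\begin{equation}\label{ent}
\E|\nabla v|^2\geq4\lambda_1(X).
\end{equation}
All this is recalled in \cite{M2}. By Yau's gradient estimate \cite{Y}, $|\nabla v|\leq C$. In particular $\nu_y\leq C(R)\nu_x$ when $d(x,y)\leq R$. Define $b=v/(2m)$ and
\begin{gather*}
T=\nabla^2b-g+db\otimes db-Jdb\otimes Jdb,\\
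e(x)=\int\Big(|T|^2+(|\nabla b|^2-1)^2\Big)(x)\,d\nu_x .
\end{gather*}

\begin{lemma}\label{error}
We have $\av_Me\leq C\delta$.
\end{lemma}

\noindent\textbf{Proof.} Since $\xi$ is harmonic, $q:=v_\alpha v_{\bar\alpha}=v_{\alpha\bar\alpha}$. Let $Y$ be built from the derivatives of $v$. The divergence theorem on $M$, applied to $\int Y\,d\nu_x$, gives $\E[Y_{\beta,\bar\beta}]=\E[Y_\beta v_{\bar\beta}]$. We may differentiate under the integral because the derivatives of $\xi$ are locally bounded uniformly in $\xi$.

Put $A=v_{\alpha\beta}v_{\bar\alpha}v_{\bar\beta}$ and $A'=v_{\alpha\bar\beta}v_{\bar\alpha}v_\beta$. The choice $Y_\beta=qv_\beta$ gives $\E[q_{\bar\beta}v_\beta]=0$, that is, $\E A=-\E A'$. Next take $Y_\beta=v_{\bar\alpha\beta}v_\alpha$ and $Y_\beta=v_{\alpha\beta}v_{\bar\alpha}$. The Ricci identities $v_{\bar\alpha\beta\bar\beta}=q_{\bar\alpha}$ and $v_{\alpha\beta\bar\beta}=q_\alpha+R_{\alpha\bar\beta}v_\beta$ give
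\[
\E|v_{\alpha\bar\beta}|^2=\E A',\qquad
\E\big[|v_{\alpha\beta}|^2+R_{\alpha\bar\beta}v_{\bar\alpha}v_\beta\big]=\E A .
\]
Let $D_1=|v_{\alpha\beta}+v_\alpha v_\beta/m|^2$ and $D_2=|v_{\alpha\bar\beta}-(q/m)g_{\alpha\bar\beta}|^2$. Expanding these squares, we find
\[
\E\Big[D_1+\frac{m+2}{m}D_2+\frac{m+1}{m^2}q^2\Big]=-\E[R_{\alpha\bar\beta}v_{\bar\alpha}v_\beta]\leq2(m+1)\E q .
\]
By (\ref{ent}), $\E q\geq2\lambda_1(X)$. Therefore
\[
\E\Big[D_1+\frac{m+2}{m}D_2+\frac{m+1}{m^2}(q-2m^2)^2\Big]\leq2(m+1)(2m^2-\E q)\leq4(m+1)\delta .
\]
The lemma follows because $2mT_{\alpha\beta}=v_{\alpha\beta}+v_\alpha v_\beta/m$, $2mT_{\alpha\bar\beta}=v_{\alpha\bar\beta}-2mg_{\alpha\bar\beta}$ and $|\nabla b|^2=q/(2m^2)$. \hfill$\square$

\medskip
If $F$ on $X\times X$ is invariant under the diagonal action of $\Gamma$, and is nonnegative or integrable, then unfolding gives
\begin{equation}\label{swap}
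\int_M\int_XF(x,y)\,dy\,dx=\int_M\int_XF(y,x)\,dy\,dx .
\end{equation}
Together with the Bishop--Gromov inequality and Lemma \ref{error}, this implies
\begin{equation}\label{local}
\av_{x\in M}\big(\av_{B_R(x)}e\big)\leq C(R)\delta .
\end{equation}

\subsection{The cover near a typical point}

Call a sequence of pointed covers $(X_i,x_i)$ \emph{good} if $\av_{B_R(x_i)}e\to0$ for every $R$.

\begin{lemma}\label{conv}
A good sequence converges to $(H,o)$ in the pointed Gromov--Hausdorff sense.
\end{lemma}

\noindent\textbf{Proof.} For $\zeta$ in the unit sphere of $T_oH=\mathbb{C}^m$, consider the Busemann function
\[
b_\zeta(z)=\log|1+\langle z,\zeta\rangle|-\tfrac12\log(1-|z|^2).
\]
It satisfies $\nabla b_\zeta(o)=\zeta$, $|\nabla b_\zeta|=1$ and $T=0$, and $e^{-2mb_\zeta}$ is a Poisson kernel. Let $\sigma$ be the uniform probability measure on the sphere.

Let $c:[0,t]\to X$ be a unit speed geodesic with $c(0)=y$ and $t\leq R$. Put
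\[
I(c)=\sqrt{e(y)}+\int_0^t\sqrt{e(c(s))}\,ds .
\]
Identify $T_yX$ with $\mathbb{C}^m$ by a unitary map. Let $w=c'(0)$, $p=\exp_o(tw)\in H$, and $\zeta=\zeta(\xi)=\nabla b(y)/|\nabla b(y)|$, taking a fixed unit vector if $\nabla b(y)=0$. In a parallel frame along $c$, the bounded vector $Y=\nabla b$ satisfies
\[
Y'=w-g(Y,w)Y+g(JY,w)JY+T(w,\cdot).
\]
The gradient of $b_\zeta$ satisfies the same equation with $T=0$. Applying Gronwall's inequality and integrating in $\xi$, we get
\begin{equation}\label{ode}
\int\Big(|b(c(t))-b(y)-b_\zeta(p)|+|\nabla b(c(t))-\nabla b_\zeta(p)|\Big)d\nu_y\leq C(R)I(c).
\end{equation}
Here the gradients are compared by parallel translation, which is unitary.

Let $a_R(y)$ be the average of $I(c)$ over all geodesics of length $R$ starting at $y$. Let $F(y,y')$ be the infimum of $I(c)$ over minimizing geodesics from $y$ to $y'$. Along a good sequence, the average of $a_R$ over $B_R(x_i)$ tends to zero, by the invariance of the Liouville measure. The average of $F$ over $B_R(x_i)\times B_R(x_i)$ tends to zero by the segment inequality \cite[Theorem 2.11]{CC1}. By Bishop--Gromov, a subset of almost full measure in either space is almost dense. A diagonal argument lets us move $x_i$ by $o(1)$ so that
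\begin{equation}\label{base}
a_R(x_i)\to0,\qquad \av_{B_R(x_i)}F(x_i,\cdot)\to0\qquad\text{for every }R.
\end{equation}

Let $\sigma_y$ be the image of $\nu_y$ under $\xi\mapsto\zeta(\xi)$. We first claim that
\begin{equation}\label{unif}
a_1(y_i)\to0\quad\text{implies}\quad\sigma_{y_i}\to\sigma .
\end{equation}
Indeed, $\int e^{-2m(b(y')-b(y))}d\nu_y=1$ for all $y'$. By (\ref{ode}), any weak limit of $\sigma_{y_i}$ has Poisson integral equal to $1$ on $B_1(o)$, and hence on $H$ by analyticity. A measure is determined by its Poisson integral, so the limit is $\sigma$.

Next we recover distances from the functions $b$. Put
\[
D(y,y')=\int e^{2(b(y')-b(y))}d\nu_y,\qquad \Phi(t)=\cosh^2t+\frac1m\sinh^2t .
\]
Since $e^{b_\zeta(\exp_otw)}=|\cosh t+\langle w,\zeta\rangle\sinh t|$, we have $\int e^{2b_\zeta(\exp_otw)}d\sigma=\Phi(t)$. By homogeneity, for all $p,p'\in H$,
\begin{equation}\label{model}
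\int e^{2(b_\zeta(p')-b_\zeta(p))-2mb_\zeta(p)}d\sigma=\Phi(d(p,p')).
\end{equation}
On $X_i$, the function $\log D$ is uniformly Lipschitz. Any pair of points of $B_R(x_i)$ can be moved by $o(1)$ to a pair $(y,y')$ with $a_1(y)$ and $F(y,y')$ both $o(1)$. Hence (\ref{ode}) and (\ref{unif}) give
\begin{equation}\label{dist}
D(y,y')=\Phi(d(y,y'))+o(1)\quad\text{uniformly on }B_R(x_i)\times B_R(x_i).
\end{equation}

Now normalize $b(x_i)=0$, and compute $\zeta(\xi)$ at $x_i$. Say that $y\in X_i$ and $p\in H$ are $\varepsilon_i$-related if $\int|b(y)-b_\zeta(p)|\,d\nu_{x_i}\leq\varepsilon_i$. By (\ref{ode}) and (\ref{base}), there are $\varepsilon_i\to0$ such that every point of either of the closed balls $B_R(x_i)$, $B_R(o)$ is related to a point of the other. Also $x_i$ is related to $o$. If $y,y'$ are related to $p,p'$, then by (\ref{unif}) and (\ref{model}),
\[
D(y,y')=\int e^{2(b(y')-b(y))-2mb(y)}d\nu_{x_i}=\Phi(d(p,p'))+o(1).
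\]
As $\Phi$ is strictly increasing, (\ref{dist}) shows that $d(y,y')=d(p,p')+o(1)$. \hfill$\square$

\subsection{A gap for forms}

The next lemma is a Bochner argument of the kind used in \cite{LW1,LW2}.

\begin{lemma}\label{gap}
Let $Z^m$ be a complete K\"ahler manifold with $Ric\geq-2(m+1)$ and $\lambda_1(Z)\geq m^2-\frac12$. On $L^2$ forms of type $(p,0)$ or $(0,p)$ with $p<m$, and of type $(m,q)$ with $q>0$, the Hodge Laplacian is bounded below by a positive constant depending only on $m$. In particular, $Z$ has no nonzero $L^2$ harmonic $1$-form.
\end{lemma}

\noindent\textbf{Proof.} Let $\alpha$ be a compactly supported $(p,0)$-form. Write $\nabla=\nabla'+\nabla''$ by type, so that $|\nabla''\alpha|=|\bar\partial\alpha|$. Commuting derivatives gives, for every $p\leq m$,
\begin{equation}\label{bochner}
\|\nabla'\alpha\|^2\leq\|\bar\partial\alpha\|^2+2p(m+1)\|\alpha\|^2 .
\end{equation}
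Differentiating $|\alpha|^2$ gives $\sqrt2\,|\nabla|\alpha||\leq|\nabla'\alpha|+|\nabla''\alpha|$. If $p<m$, $\|\alpha\|=1$ and $t=\|\bar\partial\alpha\|$, it follows that
\[
\sqrt{2m^2-1}\leq\sqrt{2\lambda_1(Z)}\leq t+\sqrt{t^2+2m^2-2}.
\]
So $t$ is bounded away from zero. The Hodge Laplacian equals $2\bar\partial^*\bar\partial$ on $(p,0)$-forms, and it commutes with conjugation and with the Hodge star. This gives all the stated cases. \hfill$\square$

\subsection{The limit group}

From now on we consider a sequence $M_i$ with $\delta_i\to0$ and $\Vol(M_i)\leq V$, and we pass to subsequences freely. Along a good sequence of base points, $\Gamma_i$ subconverges to a closed group $G$ of isometries of $H$.

\begin{lemma}\label{discrete}
There is a good sequence of base points for which $G$ is discrete.
\end{lemma}

\noindent\textbf{Proof.} For an isometry $\gamma$, let $|\gamma|_y=\sup_{z\in B_1(y)}d(z,\gamma z)$. For positive integers $t,k$, define $\Gamma_i$-invariant functions
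\begin{gather*}
n_k(y)=\#\{\gamma\in\Gamma_i:|\gamma|_y\leq1/k\},\\
p_{t,k}(x)=\frac1{\Vol B_t(o)}\int_{B_t(x)}\operatorname{sgn}\big(n_k(x)-n_k(y)\big)\,dy .
\end{gather*}
We have $|p_{t,k}|\leq C(t)$, and $\av_{M_i}p_{t,k}=0$ by (\ref{swap}).

The functions $p_{t,k}$ and $\min(1,\av_{B_t(x)}e)$ map $M_i$ to a fixed countable product of compact intervals. Let $\mathbb{P}$ be a weak limit of the images of normalized volume. Every point in the support of $\mathbb{P}$ is a limit of values at points $x_i$. By (\ref{local}) such a sequence is good, so $|p_{t,k}|\leq1$ on the support by Lemma \ref{conv} and volume convergence. Each $p_{t,k}$ has $\mathbb{P}$-mean zero. Applying Fatou's lemma twice, we find a good sequence $x_i$ with
\begin{equation}\label{fatou}
\liminf_{t\to\infty}\ \liminf_{k\to\infty}\ \lim_{i\to\infty}p_{t,k}(x_i)\leq0 .
\end{equation}

Let $\mathfrak g\subset\mathfrak{su}(m,1)$ be the Lie algebra of the limit group $G$. If $\mathfrak g=\mathfrak{su}(m,1)$, then the diameter of $M_i$ tends to zero. By the generalized Margulis lemma \cite{KW}, $\Gamma_i$ is then virtually nilpotent for large $i$. So $X_i$ has polynomial growth and $\lambda_1(X_i)=0$, which is false.

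Suppose then that $\mathfrak g$ is a proper nonzero subalgebra. The counting measures of $\Gamma_i$, divided by $n_1(x_i)$, subconverge to a left Haar measure $\mu$ on $G$. Indeed, a compact set is covered by finitely many translates of $\{|g|_o<1/2\}$, so these measures are locally bounded. Any limit is left invariant and gives mass at least $1$ to $\{|g|_o\leq1\}$. Consider the open set
\[
U_k=\big\{y\in H:\ \mu\{|g|_y\leq1/k\}<\mu\{|g|_o<1/k\}\big\}.
\]
If $y_i\to y\in U_k$, then $n_k(y_i)<n_k(x_i)$ for large $i$. By convergence of the Riemannian measures,
\begin{equation}\label{plow}
\lim_ip_{t,k}(x_i)\geq2\,\frac{\Vol(U_k\cap B_t(o))}{\Vol B_t(o)}-1 .
\end{equation}
For a Killing field $A$, let $|A|_y=\sup_{B_1(y)}|A|$. As $k\to\infty$, the ratio of the two measures defining $U_k$ tends to
\[
\rho(y)=\frac{\operatorname{Leb}\{A\in\mathfrak g:|A|_y\leq1\}}{\operatorname{Leb}\{A\in\mathfrak g:|A|_o\leq1\}} .
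\]
Let $\Lambda\in\bigwedge^{\dim\mathfrak g}\mathfrak{su}(m,1)$ be the product of a basis of $\mathfrak g$, and fix a norm on this space. For $y=h\cdot o$ we have $|A|_y=|\Ad(h^{-1})A|_o$, so $\rho(y)\leq C'/\|\Ad(h^{-1})\Lambda\|$ with $C'$ independent of $h$.

Write $h=\kappa a_t$, where $\kappa\in U(m)$ and $a_t$ is the group of translations along a geodesic through $o$. The norm $\|\Ad(h^{-1})\Lambda\|$ tends to infinity with $t$ unless $\Ad(\kappa^{-1})\Lambda$ lies in the sum $W$ of the eigenspaces not expanded by $a_t^{-1}$. This is an analytic condition on $\kappa$, so it holds either on a null set or for all $\kappa$.

Suppose it holds for all $\kappa$. The space $W$ is invariant under a minimal parabolic subgroup, so by the Iwasawa decomposition it contains the representation generated by $\Lambda$. The weights of this representation have one sign and sum to zero, so they vanish and the representation is trivial. Then $\mathfrak g$ is an ideal, which is impossible.

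Thus $\rho\to0$ along almost every ray from $o$, and the proportion of $B_t(o)$ on which $\rho<1$ tends to $1$. By (\ref{plow}) and Fatou's lemma, the left side of (\ref{fatou}) equals $1$. This contradiction shows that $\mathfrak g=0$. \hfill$\square$

\medskip
Fix these base points. We next check that $G$ is a torsion-free lattice. Similar arguments appear in \cite[Section 2]{CRX}, where the first one is credited to Pan and Rong.

Choose $r>0$ so that no nontrivial $g\in G$ has $|g|_o\leq r$. All elements of the finite set $K_i=\{\gamma\in\Gamma_i:|\gamma|_{x_i}\leq r\}$ converge to the identity, so $K_i$ is eventually a group. Both $X_i$ and $X_i/K_i$ converge to $H$. Comparing the volumes of their unit balls gives $|K_i|=1$ for large $i$. Consequently each $g\in G$ is the limit of elements $g_i\in\Gamma_i$ that are eventually unique, and $(gg')_i=g_ig_i'$ for large $i$. On a finitely presented subgroup of $G$, the map $g\mapsto g_i$ therefore defines a homomorphism for large $i$, if we prescribe it on generators.

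Suppose $g\in G$ has prime order $p$. It fixes a point $y\in H$, and $g_i$ generates a free action of $\mathbb{Z}_p$ on $X_i$. Choose $y_i\to y$, and let $O_j$ be the union of the $\mathbb{Z}_p$-translates of $B_j(y_i)$. For $j\leq2m+2$ and large $i$, the embedded image of $B_{j+1/2}(y)$ lies between $O_j$ and $O_{j+1}$. So the inclusion $O_j\subset O_{j+1}$ is null-homotopic. Coning off one step at a time, we get an equivariant map from the $j$-fold join of $\mathbb{Z}_p$ to $O_j$. For $j=2m+2$ the join is $2m$-connected. By Dold's theorem \cite{D}, it has no equivariant map to a free $\mathbb{Z}_p$-space of dimension $2m$. So $G$ is torsion free.

It follows that $M_i$ converges, in the pointed sense, to the manifold $Y=H/G$. By volume convergence, $\Vol(Y)\leq V$.

\subsection{Cusps cannot occur}

Let $P$ be a lattice in the Heisenberg group $\mathcal H$ of dimension $2m-1$, and let $c$ generate its center. The nilmanifold $N=P\backslash\mathcal H$ is a circle bundle over a torus $\mathbb{T}$ of dimension $2m-2$, and the fiber represents $c$. Let $\theta$ be the invariant contact form with integral $1$ on each fiber, and put
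\[
\ell=\Big|\int_N\theta\wedge(d\theta)^{m-1}\Big|>0 .
\]
The following lemma has no analogue for the torus cross-section of a real hyperbolic cusp.

\begin{lemma}\label{cs}
Let $f:N\to Z$ be a map to a manifold, surjective on fundamental groups, with $f_*[N]=0$ in $H_{2m-1}(Z;\mathbb{Z})$. Then $f_*c$ has order at most $\ell$.
\end{lemma}

\noindent\textbf{Proof.} We may take $f$ smooth. If the conclusion fails, $\pi_1(Z)$ has a quotient $Q$ in which the central element $c$ has finite order $d>\ell$.

The commutator is a nondegenerate alternating form on $P/\langle c\rangle=\mathbb{Z}^{2m-2}$. Write this lattice as $L_0\oplus L_1$, with $L_0$ isotropic of rank $m-1$. The preimage in $P$ of $L_0\oplus dL_1$ maps to an abelian subgroup of $Q$ of index at most $d^{m-1}$. Extend the character $c\mapsto e^{2\pi\sqrt{-1}/d}$ to this subgroup and induce it to $Q$. We obtain a unitary representation of dimension $n\leq d^{m-1}$ in which $c$ acts by the scalar $e^{2\pi\sqrt{-1}/d}$. Let $\nabla^0$ be the pull-back to $N$ of the associated flat connection on $Z$.

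Cheeger and Simons \cite{CS} attach an element of $\mathbb{R}/\mathbb{Z}$ to each unitary connection and each smooth $(2m-1)$-cycle. It is additive in the cycle and natural under smooth maps. On the boundary of a chain it equals the integral over the chain of $\operatorname{tr}(\sqrt{-1}\,\Omega/2\pi)^m$, where $\Omega$ is the curvature. Since $f_*[N]=0$, the invariant of $\nabla^0$ on $N$ vanishes.

Now let $\nabla^t=\nabla^0\pm t(2\pi\sqrt{-1}/d)\,\theta$, with the sign chosen so that $\nabla^1$ has trivial holonomy on the fibers. The curvature of $\nabla^1$ is a multiple of $d\theta$, which is horizontal. So $\nabla^1$ is pulled back from $\mathbb{T}$. Its invariant on $N$ also vanishes, because $\dim\mathbb{T}<2m-1$.

Applying the boundary formula to $N\times[0,1]$, we conclude that
\[
\frac n{d^m}\Big|\int_{N\times[0,1]}\big(d(t\theta)\big)^m\Big|=\frac{n\ell}{d^m}
\]
is an integer. But $0<n\ell/d^m\leq\ell/d<1$. \hfill$\square$

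\medskip
Suppose that $Y$ is not compact. Then it has a cusp, and $P=G\cap\mathcal H$ is a lattice in the Heisenberg group $\mathcal H$ at the corresponding boundary point \cite{GR}. Let $Q_i\subset\Gamma_i$ be the image of $P$ under $g\mapsto g_i$, and put $Z_i=X_i/Q_i$. Since $c_i^k\to c^k\neq1$ for each $k\geq1$, the order of $c_i$ tends to infinity or is infinite.

We claim that $Q_i$ converges to $P$. Any limit $G'$ lies between $P$ and $G$, is two-step nilpotent, and centralizes $c$. The centralizer of $c$ is $\mathcal H\rtimes U(m-1)$. By nilpotency, the unitary part $A$ of an element of $G'$ satisfies $(A-1)^2=0$ on the lattice $P/\langle c\rangle\subset\mathbb{C}^{m-1}$. So $A=1$ and $G'=P$.

Hence $Z_i$ converges to $H/P\cong\mathbb{R}\times N$. For large $i$ we get a topological embedding $f_i:N\to Z_i$ with a product neighborhood. The induced map $P\to\pi_1(Z_i)=Q_i$ is $g\mapsto g_i$. To see this, note that near a given compact set distinct $Q_i$-translates of a point stay a definite distance apart. The lift of the image of a loop therefore follows the corresponding path in $H$.

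In particular $f_i$ is surjective on fundamental groups. The intersection number with $f_i(N)$ thus vanishes on every loop, and $f_i(N)$ separates $Z_i$ into two sides.

We claim that one side is relatively compact. Since $Q_i$ is amenable, $\lambda_1(Z_i)=\lambda_1(X_i)$ by \cite{BMP}, so Lemma \ref{gap} applies to $Z_i$. Let $\phi$ be a smooth function which, outside a compact set, equals $0$ on one side and $1$ on the other. There are no nonzero $L^2$ harmonic $1$-forms, so $d\phi$ is an $L^2$ limit of forms $d\phi_k$ with $\phi_k\in C_c^\infty$. Since $\lambda_1(Z_i)>0$, the $\phi_k$ converge in $L^2$, and their limit differs from $\phi$ by a constant. So one side has finite volume. The unit balls of $Z_i$ have volume bounded below because $Z_i$ covers the compact manifold $M_i$. The claim follows.

Thus $f_{i*}[N]=0$. By Lemma \ref{cs}, $c_i$ has order at most $\ell$, which is a contradiction for large $i$. So $Y$ is compact.

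Now $M_i$ converges to $Y$ and is diffeomorphic to it for large $i$. A cover of $Y$ of degree at most two is a holomorphic ball quotient. By Siu's theorem \cite{S}, the corresponding cover of $M_i$ is biholomorphic to that quotient or to its conjugate. Hence $X_i$ is biholomorphic to the ball. By Mostow rigidity, $Y$ is isometric to $M_i$ with its complex hyperbolic metric.

Applied to a sequence of counterexamples with $\varepsilon\to0$, this proves Theorem 1 under the volume bound. The other case follows from Theorem 2, whose proof uses only Sections 2.1--2.3. \textbf{Q.E.D.}

\section{Proof of Theorem 2}

By Lemma \ref{gap} and Atiyah's $L^2$ index theorem \cite{A},
\begin{equation}\label{index}
\chi(M,K_M)=\int_M\mathcal B .
\end{equation}
Here $\mathcal B=\sum|s|^2$, summed over an orthonormal basis of the $L^2$ holomorphic $m$-forms on $X$. Let $\Pi$ be the orthogonal projection onto these forms. The gap on $(m,1)$-forms gives
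\begin{equation}\label{proj}
\|\alpha-\Pi\alpha\|\leq C\|\bar\partial\alpha\|
\end{equation}
for compactly supported $(m,0)$-forms $\alpha$.

We use the following principle. If an assertion about $(X,x)$ holds eventually along every good sequence, then it holds whenever $\av_{B_R(x)}e$ is small enough, for a suitable $R$. By (\ref{local}), it then holds on all but an arbitrarily small proportion of $M$, once $\delta$ is small.

So let $(X_i,x_i)$ be good. After moving $x_i$ by $o(1)$, which does not affect what follows, we may assume (\ref{base}). Normalize $b(x_i)=0$ and compute $\zeta=(\zeta_1,\dots,\zeta_m)$ at $x_i$. Define
\[
u_j=2m\int(\zeta_j-\mu_j)\,b\,d\nu_{x_i},\qquad\mu_j=\int\zeta_j\,d\nu_{x_i},\qquad\alpha=\partial u_1\wedge\dots\wedge\partial u_m .
\]
Fix $R>2$. We have $|\nabla u_j|\leq C$, and on $B_R(x_i)$,
\[
|\nabla^2u_j|\leq C+C(R)\sqrt e,\qquad|\partial\bar\partial u_j|\leq C(R)\sqrt e .
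\]
The last bound holds because $b_{\alpha\bar\beta}=g_{\alpha\bar\beta}+T_{\alpha\bar\beta}$ and $\zeta_j-\mu_j$ has mean zero. Hence $\bar\partial\alpha\to0$ in $L^2(B_R(x_i))$.

On $H$, expanding the logarithm gives $2m\int\zeta_jb_\zeta(z)\,d\sigma=z_j$. Let $r=d(x_i,\cdot)$. By (\ref{ode}), (\ref{base}) and (\ref{unif}), outside a set of volume $o(1)$ the $1$-jet of $(u_1,\dots,u_m)$ is $o(1)$-close to that of $(z_1,\dots,z_m)$ at a point at distance $r$ from $o$, under a unitary identification. Therefore, boundedly and in measure on $B_R(x_i)$,
\[
\bar\partial u_j\to0,\qquad(|u_j|-1)^+\to0,\qquad|\alpha|^2-\kappa\cosh^{-2(m+1)}r\to0,
\]
where $\kappa=|dz_1\wedge\dots\wedge dz_m|^2(o)$. Note that $\int_H\cosh^{-2(m+1)}d(o,\cdot)=\pi^m/m!$, the Euclidean volume of the ball.

Let $\phi$ be a cut-off function supported in $B_R(x_i)$, equal to $1$ on $B_{R-1}(x_i)$, with $0\leq\phi\leq1$ and $|\nabla\phi|\leq2$. Put $u_0=1$, $\alpha_j=\phi u_j\alpha$ and $s_j=\Pi\alpha_j$ for $0\leq j\leq m$. By volume convergence, and since $H$ has volume growth $e^{2mr}$,
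\[
\limsup_i\|\bar\partial\alpha_j\|\leq Ce^{-R},\qquad\limsup_i\|\alpha_0\|^2\leq\kappa\,\pi^m/m! .
\]
Inequality (\ref{bochner}) extends to $\alpha_j-s_j$ by a cut-off argument. With (\ref{proj}) it gives
\begin{equation}\label{close}
\limsup_i\|\alpha_j-s_j\|_{W^{1,2}}\leq Ce^{-R}.
\end{equation}

We first prove the volume bound. We have $\mathcal B\geq|s_0|^2/\|\alpha_0\|^2$. Given $\tau>0$, choose first $\rho$ small and then $R$ large. For large $i$, (\ref{close}) and volume convergence show that $x=x_i$ satisfies
\[
\av_{B_\rho(x)}\mathcal B\geq(1-\tau)\frac{m!}{\pi^m},\qquad\Vol B_\rho(y)\leq(1+\tau)\Vol B_\rho(x)\ \text{ for }y\in B_\rho(x).
\]
For small $\delta$, both inequalities therefore hold on a set $S\subset M$ of relative volume at least $1-\tau$. By (\ref{swap}),
\[
(1-\tau)^2\frac{m!}{\pi^m}\Vol(M)\leq\int_S\av_{B_\rho(x)}\mathcal B\,dx\leq(1+\tau)\int_M\mathcal B .
\]
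In view of (\ref{index}), this is the stated inequality.

To prove general type, consider the Wronskian
\[
s_0^{m+1}\,\partial(s_1/s_0)\wedge\dots\wedge\partial(s_m/s_0),
\]
which is a polynomial in the $1$-jets of the $s_j$. The same expression in the $\alpha_j$ equals $\alpha^{m+2}$ on $B_1(x_i)$. For large $i$, on most of this ball $|\alpha|\geq1/C$ and the $1$-jets of the $\alpha_j$ are bounded by $C$. By (\ref{close}) with $R$ large, the Wronskian is not identically zero. So for small $\delta$ the cover $X$ carries $L^2$ holomorphic forms $s_0,\dots,s_m$ with nonzero Wronskian.

We finish with the argument of \cite[Section 3.2]{G}. For $k\geq2$, the series $\vartheta_k(s_j)=\sum_{\gamma\in\Gamma}\gamma^*s_j^k$ converges to a section of $K_M^k$. The nonzero terms of a square summable sequence are determined, up to order, by its power sums of order at least $2$. Hence some $\vartheta_l(s_0)$ is not identically zero.

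If $K_M$ is not big, the differentials of the functions $\vartheta_k(s_j)^l/\vartheta_l(s_0)^k$ have rank less than $m$. These functions are then all constant on a small holomorphic disc, on which we may assume that $s_0$, $\vartheta_l(s_0)$ and the Wronskian do not vanish. Trivialize $K_X$ near the disc by an $l$-th root of $\vartheta_l(s_0)$. All the power sums are constant on the disc. So each $s_j$ takes only countably many values there, and is constant. This contradicts the nonvanishing of the Wronskian.

Thus $K_M$ is big. Being K\"ahler and Moishezon, $M$ is projective. \textbf{Q.E.D.}

\section{Proof of Theorem 3}

We use Calabi's ansatz \cite{Ca}. On $\mathbb{C}^m\setminus\{0\}$, let $s=\log|z|^2$, and consider the metric with potential $\varphi(s)$. Put $x=\varphi'$ and write $\varphi''=\Theta(x)$. The determinant of the metric is $x^{m-1}\Theta e^{-ms}$. With $\psi=\Theta'+(m-1)\Theta/x$, the eigenvalues of the Ricci tensor are therefore
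\[
2(m-\psi)/x\qquad\text{and}\qquad-2\psi' .
\]
The radial distance $r$ satisfies $dr=dx/(2\sqrt\Theta)$ and
\[
\Delta r=\frac{\Theta'+2(m-1)\Theta/x}{\sqrt\Theta}.
\]
The space $H$ corresponds to $\Theta=x^2+x$, with $x=\sinh^2r$.

Let $x_0=1/(m+1)$. Let $\phi:\mathbb{R}\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $L$ and $x\geq x_0$, set
\[
\Theta=x^2+\phi(x/L)\,x-\big(1-\phi(x/L)\big)\,x_0^{m+1}x^{1-m}.
\]
Since $\Theta(x_0)=0$ and $\Theta'(x_0)=1$, this defines a complete smooth K\"ahler metric on the blow-up $Z_L$ of a ball at its center. We check three ranges of $x$.
\begin{itemize}
\item For $x\leq L$ we have $\psi=(m+1)x$, so $Ric\geq-2(m+1)$. With $y=\Theta/x^2\in(0,1)$, we get $\Delta r=(m+1)y^{-1/2}+(m-1)y^{1/2}\geq2m$.
\item For $L\leq x\leq2L$ we have $\psi=(m+1)x+O(1)$, $\psi'=m+1+O(1/L)$ and $\Delta r=2m+O(1/L)$.
\item The region $x\geq2L$ is holomorphically isometric to the exterior of a ball of some radius $r_L$ in $H$. Here again $\Delta r\geq2m$.
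\end{itemize}
Thus $Ric\geq-2(m+1)-C/L$, and $\Delta r\geq2m-C/L$ off the exceptional divisor. Integrating the second inequality against $u^2$, for $u\in C_c^\infty$, gives $\lambda_1(Z_L)\geq m^2-C/L$. The divisor contributes no boundary term, since it has real codimension two.

By residual finiteness, there is a compact quotient of $H$ with a point at which the injectivity radius exceeds $r_L+L+1$. Replace the ball of radius $r_L$ about this point by the region $x\leq2L$ of $Z_L$. The result $M$ is the blow-up of the quotient at one point. Its universal cover is obtained from $H$ by the same replacement at every point of an orbit.

Choose functions $\phi_1,\phi_2$ on $\widetilde M$ with $\phi_1^2+\phi_2^2=1$ and $|\nabla\phi_j|\leq C/L$, such that $\phi_1$ equals $1$ on the modified regions and is supported within distance $L$ of them. Each component of the support of $\phi_1$ embeds isometrically in $Z_L$, and the support of $\phi_2$ embeds in $H$. For $u\in C_c^\infty(\widetilde M)$,
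\[
\int|\nabla u|^2=\sum_j\int|\nabla(\phi_ju)|^2-\sum_j\int|\nabla\phi_j|^2u^2\geq\Big(m^2-\frac CL\Big)\int u^2 .
\]
Multiplying the metric by $1+C/L$ restores the bound $Ric_M\geq-2(m+1)$ and changes $\lambda_1$ by $O(1/L)$. Taking $L$ large proves the theorem. Note that $M$ contains a rational curve, so it is not a ball quotient. \textbf{Q.E.D.}

\end{document}
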